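\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thms}{Theorem}[section]
\newtheorem{lms}[thms]{Lemma}
\newtheorem{cors}[thms]{Corollary}
\newtheorem{dfs}[thms]{Definition}
\newcommand{\T}{\mathrm{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\SAff}{\mathrm{SAff}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hocolim}{hocolim}

\title{Simple C$^*$-algebras in which not all ranks occur}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a unital simple separable AH algebra with infinitely many extreme traces in which every continuous rank function is constant. This answers the rank problem for simple C$^*$-algebras in the negative. A stably projectionless variant has no nonzero continuous rank function at all. In the other direction, we prove that all ranks occur in a unital simple separable infinite-dimensional C$^*$-algebra whenever its extreme tracial boundary is a countable union of compact finite-dimensional sets. This removes strict comparison from a theorem of Dadarlat and Toms. The obstruction behind the examples comes from irreducible representations of finite $2$-groups.
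\end{abstract}

\maketitle

\section{Introduction and statement of main results}\label{intro}

In the stabilization of a $\mathrm{II}_1$ factor, every positive real number is the dimension of a projection. A simple C$^*$-algebra may have many traces and few projections, so the analogous statement for C$^*$-algebras concerns positive operators and functions on the trace space. We show that this statement is false, even for AH algebras, and that it is true when the trace space is topologically small.

Let $A$ be a unital simple C$^*$-algebra with nonempty tracial state space $\T(A)$, and write $\partial_e\T(A)$ for the extreme boundary. The \emph{rank function} of a positive $a\in A\otimes\K$ is
\[
\iota(a)(\tau)=d_\tau(a)=\lim_{n\to\infty}\tau(a^{1/n}),\qquad \tau\in\T(A).
\]
If $a\neq0$, then $\iota(a)$ belongs to the set $\SAff(\T(A))$ of lower semicontinuous affine functions $\T(A)\to(0,\infty]$. For nonunital $A$ we regard $\iota(a)$ as a function on the cone of densely defined lower semicontinuous traces, with the topology of pointwise convergence on the Pedersen ideal. The \emph{rank problem}, attributed to N.~Brown and recorded as \cite[Problem XXIII]{STW}, asks the following for separable infinite-dimensional $A$:

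\begin{center}
Is every element of $\SAff(\T(A))$ a rank function?
\end{center}

\noindent
When this is so, one says that \emph{all ranks occur}. Dadarlat and Toms \cite[Theorem 1.1]{DT} proved that all ranks occur if $A$ has strict comparison and satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] $\partial_e\T(A)$ is compact and finite-dimensional;
\item[(ii)] $\partial_e\T(A)$ is compact, and for every $n$ some rank function takes its values in $[1/(n+1),1/n]$;
\item[(iii)] one half of any finite-valued rank function is a uniform limit of rank functions.
\end{enumerate}
Thiel proved that all ranks occur when $A$ has stable rank one (\cite{Th1}; see also \cite{APRT}). He recently showed that every strictly positive continuous affine function is a uniform limit of rank functions, with no further hypothesis on $A$ \cite{Th2}. It follows that strict comparison by traces suffices by itself. The general problem remained open; see the introduction of \cite{EHSSTW}. Our main result settles it.

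\begin{thms}\label{main}\
\begin{enumerate}
\item[(a)] There is a unital simple separable AH algebra $A$, with $\partial_e\T(A)$ compact and infinite, such that a continuous function $\T(A)\to[0,\infty)$ is a rank function if and only if it is constant.
\item[(b)] There is a simple separable ASH algebra $A$ with a nonzero bounded trace such that no nonzero positive element of $A\otimes\K$ has a finite continuous rank function.
\item[(c)] Let $A$ be a unital simple separable infinite-dimensional C$^*$-algebra with $\T(A)\neq\emptyset$. Suppose that $\partial_e\T(A)$ is a countable union of compact sets, each of which is finite-dimensional or, more generally, has property C. Then every element of $\SAff(\T(A))$ is a rank function.
\end{enumerate}
\end{thms}

\noindent
We comment on the statement and on the sources of the proof.
\begin{itemize}
\item The algebras in (a) and (b) are nuclear, so their $2$-quasitraces are traces. They are therefore also counterexamples to the quasitracial form of the problem. Part (c) concerns traces only. It assumes nothing about comparison, stable rank or exactness.
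\item An operator with continuous rank function yields positive contractions $b$ for which $b-b^2$ has arbitrarily small rank. We produce vector bundles which cannot be deformed to operators of smaller rank through such contractions. A sum of line bundles can always be so deformed, one summand at a time. We use instead the bundles associated with irreducible representations of finite $2$-groups, together with theorems of Dwyer--Zabrodsky and Broto--Levi--Oliver which descend from the Sullivan conjecture. The argument gives no bound on the dimensions of the base spaces.
\item Our inductive systems combine Goodearl's point evaluations \cite{Go} with Villadsen's idea of twisting the connecting maps by vector bundles \cite{Vi}. The closest earlier example is Toms's AH algebra without uniform property $\Gamma$ \cite{To}, where the obstruction is a characteristic class. The building block in (b) is of Razak's type \cite{Ra}.
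\item For (c) we show that a generic self-adjoint element has no atom at zero for any trace, and then apply Thiel's approximation theorem. The first step is related to the tracial approximate oscillation zero of Fu and Lin \cite{FL}. Selection theorems were applied to continuous families in $\mathrm{II}_1$ factors by Farah and Vaccaro \cite{FV}, and our patching argument is a form of one due to Ozawa \cite{Oz}.
\end{itemize}

Theorem \ref{main} determines the role of strict comparison in the theorem of Dadarlat and Toms. It is superfluous under (i). It cannot be omitted under (ii) or (iii), since the algebra in (a) satisfies both. We also deduce that a simple nuclear tracial C$^*$-algebra need not be stably isomorphic to one with only bounded traces and a compact tracial state space.

Section \ref{prelim} collects the results that we quote. Section \ref{obstruction} establishes the topological obstruction, and Section \ref{limit} builds it into a simple C$^*$-algebra. Section \ref{generic} constructs operators with continuous rank function under the hypothesis of (c). Theorem \ref{main} is proved in Section \ref{mainproof}, and the applications follow in Section \ref{apps}.

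\section{Preliminaries}\label{prelim}

Traces are extended to $\M_N(A)$ and $A\otimes\K$ without normalization. For positive $a,b\in A\otimes\K$, the notation $a\precsim b$ means that $v_nbv_n^*\to a$ for some sequence $(v_n)$. If $\|a-b\|<\epsilon$, then $(a-\epsilon)_+\precsim b$. If $x\leq y$ are self-adjoint, then $x_+\precsim y_+$, because $x_+^3\leq x_+y_+x_+$. Each $d_\tau$ is monotone for $\precsim$ and additive on orthogonal sums, and $d_\tau((a-\epsilon)_+)\nearrow d_\tau(a)$ as $\epsilon\searrow0$.

We write $\widehat Z$ for the Bousfield--Kan $\mathbb F_2$-completion of a space $Z$, passing to singular complexes where necessary, and $[X,Z]$ for the set of free homotopy classes. A \emph{mod $2$ equivalence} is a map which induces an isomorphism on $H_*(-;\mathbb F_2)$. We need the following facts from \cite[Chapters I and VI]{BK}. Completion is a functor with a natural map $Z\to\widehat Z$, which is bijective on components. It preserves finite products up to natural homotopy equivalence, and it turns mod $2$ equivalences into homotopy equivalences. If $Z$ is simply connected with finitely generated homology groups, then $Z\to\widehat Z$ is a mod $2$ equivalence, $\widehat Z$ is $2$-complete, and $\pi_j(\widehat Z)=\pi_j(Z)\otimes\mathbb Z_2$. Here $\mathbb Z_2$ denotes the $2$-adic integers.

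\begin{thms}[Dwyer--Zabrodsky \cite{DZ}; see also {\cite[Theorem 3.2]{JMO}}]\label{DZ}
Let $P$ be a finite $2$-group and $G$ a finite product of unitary groups. Let $\rho$ run over representatives of the conjugacy classes of homomorphisms $P\to G$, and let $C(\rho)$ be the centralizer of $\rho(P)$ in $G$. The homomorphisms $C(\rho)\times P\to G$, $(c,g)\mapsto c\rho(g)$, induce a homotopy equivalence
\[
\coprod_\rho \widehat{BC(\rho)}\longrightarrow\Map(BP,\widehat{BG}).
\]
\end{thms}

The union here is finite, and each $C(\rho)$ is again a product of unitary groups.

\begin{thms}[Broto--Levi--Oliver {\cite[Proposition 4.2]{BLO}}]\label{BLO}
Let $P$ be a finite $2$-group and $\mathcal F$ a diagram of spaces indexed by a finite poset. Suppose that for every index $S$ and every subgroup $Q\leq P$, the space $\Map(BQ,\mathcal F(S))$ is $2$-complete and has finite mod $2$ cohomology in each degree. Then the natural map
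\[
\big(\hocolim\Map(BP,\mathcal F)\big)^{\wedge}\longrightarrow\Map\big(BP,(\hocolim\mathcal F)^\wedge\big)
\]
is a homotopy equivalence.
\end{thms}

In \cite{BLO} the index category may be any finite category over which higher limits vanish above a fixed degree. Finite posets have this property.

A compact metrizable space has \emph{property C} if for every sequence of open covers $\mathcal U_n$ there are families $\mathcal V_n$ of pairwise disjoint open sets such that $\mathcal V_n$ refines $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ is a cover. Spaces of finite covering dimension have property C.

\begin{thms}[Uspenskij \cite{Us}]\label{selection}
Let $L$ be a compact metrizable space with property C, let $E$ be a Banach space, and let $O\subseteq L\times E$ be open. Suppose that each fibre $O_x\subseteq E$ is nonempty and weakly contractible. Then there is a continuous map $h:L\to E$ with $h(x)\in O_x$ for all $x$.
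\end{thms}

\section{An obstruction to deforming vector bundles}\label{obstruction}

Let $H$ be a separable infinite-dimensional Hilbert space. For integers $r,R\geq1$ set
\[
Z_{r,R}=\{b\in\K(H)\mid 0\leq b\leq1,\ \rank(b-b^2)<r,\ \rank b<R\},
\]
with the norm topology. The space $I(H',H)$ of linear isometries between two such Hilbert spaces is contractible in the strong topology, and $(v,b)\mapsto vbv^*$ is jointly continuous for compact $b$. Hence $Z_{r,R}$ is independent of $H$ up to canonical homotopy equivalence. Likewise, if $\mathrm{Gr}_d$ is the space of rank $d$ projections, then direct sum defines a map $\mathrm{Gr}_d\times Z_{r,R}\to Z_{r,R+d}$ up to homotopy.

For $b\in Z_{r,R}$, let $\lambda_1\geq\lambda_2\geq\cdots$ be its eigenvalues, and put $\lambda_0=1$. Let $S(b)=\{s\geq0\mid\lambda_s>\lambda_{s+1}\}$. For $s\in S(b)$ let $p_s(b)$ be the spectral projection for the $s$ largest eigenvalues, with $p_0(b)=0$. Then $b$ is the convex combination
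\[
b=\sum_{s\in S(b)}(\lambda_s-\lambda_{s+1})\,p_s(b),
\]
and
\[
\rank b=\max S(b),\qquad \rank(b-b^2)=\max S(b)-\min S(b).
\]
For nonempty $S\subseteq\{0,\ldots,R-1\}$ put $U_S=\{b\in Z_{r,R}\mid S\subseteq S(b)\}$. The sets $U_{\{s\}}$ form a finite open cover of $Z_{r,R}$, and the $U_S$ are their intersections. The set $U_S$ is nonempty exactly when $\max S-\min S<r$. Let $\mathcal S$ be the poset of these $S$.

For $S=\{s_0<\cdots<s_j\}\in\mathcal S$, let $\mathrm{Fl}_S$ be the space of increasing families of projections $(p_s)_{s\in S}$ with $\rank p_s=s$. It is the quotient of the contractible space of isometries $\C^{s_j}\to H$ by the free action of
\[
G_S=\mathrm U(s_0)\times \mathrm U(s_1-s_0)\times\cdots\times \mathrm U(s_j-s_{j-1}),
\]
so it is a model for $BG_S$. We embed it in $U_S$ by $(p_s)\mapsto|S|^{-1}\sum_{s\in S}p_s$.

\begin{lms}\label{cover}
For $S\in\mathcal S$ there is a deformation retraction of $U_S$ onto $\mathrm{Fl}_S$ which commutes with unitary conjugation. The space $Z_{r,R}$ has finitely many components, each simply connected and with finitely generated homology groups.
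\end{lms}

\begin{proof}
The map $p_s$ is continuous on $U_{\{s\}}$. Move $b\in U_S$ along the segment to $|S|^{-1}\sum_{s\in S}p_s(b)$. Only the coefficients in the convex combination above change, and those indexed by $S$ stay positive. This gives the retraction. Finite generation follows by Mayer--Vietoris.

If $r=1$, then $Z_{r,R}=\coprod_{d<R}\mathrm{Gr}_d$. Suppose that $r\geq2$ and $1\leq s<R$, and put $s'=\max\{0,s-r+1\}$. Then
\[
U_{\{s\}}\cap\bigcup_{j<s}U_{\{j\}}=\bigcup_{s'\leq j<s}U_{\{j,s\}}.
\]
The sets on the right are path connected, and all contain the nonempty set $U_{\{s',\ldots,s\}}$. Each $U_{\{s\}}$ is simply connected. By van Kampen's theorem and induction, so is $Z_{r,R}$.
\end{proof}

Let $P$ be a finite $2$-group. We take for $BP=EP/P$ a CW complex with finitely many cells in each dimension. Let $\lambda$ be the representation of $P$ on $H_P=\ell^2(P)\otimes H$ by left translation. Write $Z_{r,R}^P$, $U_S^P$ and $\mathrm{Fl}_S^P$ for the spaces defined as above from operators on $H_P$ that commute with $\lambda(P)$. Direct sums of such operators are formed using $1\otimes w$ for some $w\in I(H\oplus H,H)$.

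Since $P$ acts freely on $EP$ and $I(H_P,H)$ is contractible, there is a continuous map $u:EP\to I(H_P,H)$ with $u(zg)=u(z)\lambda(g)$. It is unique up to equivariant homotopy. Define
\[
\Theta:Z^P_{r,R}\times BP\to Z_{r,R},\qquad \Theta(b,[z])=u(z)bu(z)^*.
\]
These maps commute with the inclusions obtained by increasing $R$. They commute with direct sums up to homotopy, because any two equivariant maps $EP\to I(H_P\oplus H_P,H)$ are equivariantly homotopic.

\begin{lms}\label{fixed}
For every CW complex $X$, the map $\Theta$ induces a bijection
\[
\Theta_*:[X,\widehat{Z^P_{r,R}}]\longrightarrow[X\times BP,\widehat Z_{r,R}].
\]
\end{lms}

\begin{proof}
As $\Theta$ preserves eigenvalues, it maps $U_S^P\times BP$ into $U_S$ and $\mathrm{Fl}_S^P\times BP$ into $\mathrm{Fl}_S$. By Lemma \ref{cover}, $U_S^P$ deformation retracts onto $\mathrm{Fl}^P_S$.

The isomorphism types of invariant flags correspond to the conjugacy classes of homomorphisms $\rho:P\to G_S$, and the type is locally constant on $\mathrm{Fl}_S^P$. The flags of type $\rho$ form the space $J_\rho/C(\rho)$, where $J_\rho$ consists of the equivariant isometries $(\C^{\max S},\rho)\to H_P$. Every irreducible representation has infinite multiplicity in $H_P$, so $J_\rho$ is contractible. Thus $\mathrm{Fl}_S^P=\coprod_\rho BC(\rho)$.

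On $BC(\rho)\times BP$, the map $\Theta$ is covered by the map $(v,z)\mapsto u(z)v$ on $J_\rho\times EP$. We have $u(zg)vc=u(z)v\rho(g)c$ for $g\in P$ and $c\in C(\rho)$. Hence $\Theta:BC(\rho)\times BP\to BG_S$ is induced by the homomorphism in Theorem \ref{DZ}. It follows that the adjoint map
\[
U_S^P\longrightarrow\Map(BP,\widehat U_S)
\]
is a mod $2$ equivalence. It is natural in $S$.

A space is weakly equivalent to the homotopy colimit of the intersections of a finite open cover \cite{Se}. We therefore have two rows of mod $2$ equivalences
\[
\begin{array}{ccccc}
Z^P_{r,R}&\longleftarrow&\hocolim_{\mathcal S} U_S^P&\longrightarrow&\hocolim_{\mathcal S}\Map(BP,\widehat U_S),\\[1mm]
Z_{r,R}&\longleftarrow&\hocolim_{\mathcal S} U_S&\longrightarrow&\hocolim_{\mathcal S}\widehat U_S.
\end{array}
\]
In each column the product of the upper space with $BP$ maps to the lower space, by $\Theta$ in the first two columns and by evaluation in the third. These maps commute with the rows. Theorem \ref{DZ}, applied to the subgroups of $P$, shows that the diagram $S\mapsto\widehat U_S$ satisfies the hypothesis of Theorem \ref{BLO}. So after completion the adjoint map in the third column is a homotopy equivalence. The same is then true in the first column:
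\[
\widehat{Z^P_{r,R}}\simeq\Map(BP,\widehat Z_{r,R}).
\]
Now apply $[X,-]$.
\end{proof}

\begin{dfs}
A complex vector bundle $E$ of rank $d\geq1$ over a CW complex $X$ is \emph{$(r,R)$-rigid} if the two maps
\[
[X,\widehat Z_{r,R}]\xrightarrow{\ E\oplus-\ }[X,\widehat Z_{r,R+d}]\longleftarrow[X,\widehat Z_{r,d}]
\]
have disjoint images. The first is induced by direct sum with a classifying map $X\to\mathrm{Gr}_d$ for $E$, and the second by inclusion.
\end{dfs}

Every nonzero bundle over a point is $(1,R)$-rigid. Indeed, the components of $\widehat Z_{1,R+d}$ are indexed by rank, and the two images consist of the ranks $\geq d$ and the ranks $<d$.

Let $V$ be an irreducible unitary representation of $P$ of dimension $k$, and let $F=EP\times_PV$ be the associated bundle over $BP$. We write $\boxtimes$ for the external tensor product.

\begin{lms}\label{step}
If $E$ is $(r,R)$-rigid over $X$, then $E\boxtimes F$ is $(kr,kR)$-rigid over $X\times BP$.
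\end{lms}

\begin{proof}
Let $e:X\to\mathrm{Gr}_d$ classify $E$. Let $p_V$ be the projection onto an invariant subspace of $\ell^2(P)$ isomorphic to $V$, and set $e'=p_V\otimes e$. Then $(x,y)\mapsto\Theta(e'(x),y)$ classifies $E\boxtimes F$.

Suppose that $E\boxtimes F$ is not $(kr,kR)$-rigid. By Lemma \ref{fixed} and the compatibility of $\Theta$ with sums and inclusions, there are $\beta\in[X,\widehat{Z^P_{kr,kR}}]$ and $\gamma\in[X,\widehat{Z^P_{kr,kd}}]$ such that
\begin{equation}\label{equivariant}
e'\oplus\beta=\gamma\quad\text{in }\ [X,(Z^P_{kr,k(R+d)})^\wedge].
\end{equation}

Let $q$ be a minimal projection in the simple summand of $\C[P]$ which corresponds to $V$. For an operator $b$ commuting with $\lambda(P)$, let $\mu(b)$ be its restriction to $\lambda(q)H_P$. The rank of $\mu(b)$ is the multiplicity of $V$ in the range of $b$, so $k\rank\mu(b)\leq\rank b$. Applying this to $b$ and to $b-b^2$, we obtain continuous maps
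\[
\mu:Z^P_{kr,kR'}\to Z_{r,R'},\qquad R'\geq1.
\]
They respect sums and inclusions, and $\mu\circ e'$ classifies $E$. Completing them and applying them to \eqref{equivariant} gives $E\oplus\mu_*\beta=\mu_*\gamma$ in $[X,\widehat Z_{r,R+d}]$. This contradicts the rigidity of $E$.
\end{proof}

To pass to compact spaces, call a finite connected CW complex \emph{admissible} if its reduced integral homology groups are finite. Finite products of admissible complexes are admissible. For $N\geq1$, let $W_N\subseteq BP$ consist of the $N$-skeleton and a set of $(N+1)$-cells whose boundaries form a basis for the rational cellular $N$-cycles. Such cells exist because $BP$ is rationally acyclic. The complexes $W_N$ are admissible, increase with $N$, and exhaust $BP$.

\begin{lms}\label{finite}
If $X$ is admissible and $E$ is $(r,R)$-rigid over $X$, then $E\boxtimes F$ is $(kr,kR)$-rigid over $X\times W_N$ for all sufficiently large $N$.
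\end{lms}

\begin{proof}
Let $Z$ be any one of the spaces $\widehat Z_{r',R'}$. By Lemma \ref{cover} it has finitely many components. Each is simply connected, with homotopy groups $\pi_j$ finitely generated over $\mathbb Z_2$. By the universal coefficient theorem, $H^i(X\times W_N;\pi_j)$ is finite for $i\geq1$. Induction along the Postnikov tower shows that $\Map(X\times W_N,Z)$ has finitely many components, each with finite fundamental group: the groups which contribute are $H^j(X\times W_N;\pi_j)$ and $H^{j-1}(X\times W_N;\pi_j)$ for finitely many $j\geq2$. The $\lim^1$ terms in the Milnor sequence \cite[IX.3.1]{BK} thus vanish at every base point, and
\[
[X\times BP,Z]=\varprojlim_N\,[X\times W_N,Z].
\]

The pairs $(\beta,\gamma)$ which witness the failure of rigidity over $X\times W_N$ form a finite set. These sets form an inverse system under restriction. If all were nonempty, then the inverse limit would be nonempty, and rigidity would fail over $X\times BP$. By Lemma \ref{step}, one of the sets is therefore empty, and so are all later ones.
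\end{proof}

The next theorem is all that we shall use from this section. Set $k_n=2^n$ and $K_n=k_1\cdots k_n$, with $K_0=1$. Given bundles $F_j$ over spaces $Y_j$, write
\[
Y_{n,m}=Y_{n+1}\times\cdots\times Y_m,\qquad F_{n,m}=F_{n+1}\boxtimes\cdots\boxtimes F_m.
\]
For $m=n$ these are a point and $\C$.

\begin{thms}\label{bundles}
There are finite connected CW complexes $Y_j$ of positive dimension, and vector bundles $F_j$ of rank $k_j$ over $Y_j$, $j\geq1$, with the following property. Let $1\leq n\leq m$, $1\leq d\leq nK_n$ and $r=K_m/K_n$. Let
\[
b:[0,1]\times Y_{n,m}\to Z_{r,nK_m}\quad\text{and}\quad e:Y_{n,m}\to\mathrm{Gr}_{dr}
\]
be continuous. Suppose that $e$ classifies $F_{n,m}^{\oplus d}$ and that $b(0,y)e(y)=e(y)$ for all $y$. Then $\rank b(1,y)\geq dr$ for some $y$.
\end{thms}

\begin{proof}
We choose admissible complexes $Y_m$ and bundles $F_m$ inductively, so that $F_{n,m}^{\oplus d}$ is $(K_m/K_n,nK_m)$-rigid whenever $1\leq n\leq m$ and $1\leq d\leq nK_n$. For $n=m$ this is automatic. At stage $m$, let $P$ be the product of $m$ copies of the quaternion group of order $8$. It has an irreducible representation of dimension $k_m$. Apply Lemma \ref{finite} to the finitely many bundles $F_{n,m-1}^{\oplus d}$ with $n<m$ and $d\leq nK_n$. Take $Y_m=W_N$ and $F_m=F|_{W_N}$ for an $N\geq1$ which works for all of them.

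Let $b$ and $e$ be as in the statement, and put $R=nK_m$. Then $\beta=b(0,\cdot)-e$ takes values in $Z_{r,R}$ and is orthogonal to $e$. Rotating $\beta$ into the second summand of $H\oplus H$ gives a homotopy from $b(0,\cdot)$ to $e\oplus\beta$ in $Z_{r,R+dr}$. Hence $b(1,\cdot)$ is homotopic to $e\oplus\beta$ in that space. By rigidity, $b(1,\cdot)$ cannot take all of its values in $Z_{r,dr}$.
\end{proof}

\section{Rank functions on twisted inductive limits}\label{limit}

We construct both examples at once. They differ in the choice of a coefficient algebra $B\subseteq \mathrm C([0,1],\M_\ell)$:
\begin{enumerate}
\item[(I)] $\ell=1$, and $B=\C$ is the algebra of constant functions;
\item[(II)] $\ell=2$, and $B$ consists of the functions $z$ such that $z(0)=\mathrm{diag}(c,0)$ and $z(1)=\mathrm{diag}(c,c)$ for some $c\in\C$.
\end{enumerate}
In either case, every primitive ideal of $B$ is the kernel of a point evaluation $\mathrm{ev}_t$.

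\begin{lms}\label{spread}
For each $s\in[0,1]$ there is a $*$-homomorphism $\rho_s:B\to\M_4(B)$, unital in case \textup{(I)}, such that $\mathrm{ev}_s$ is a subrepresentation of $\mathrm{ev}_t\circ\rho_s$ for every $t\in[0,1]$.
\end{lms}

\begin{proof}
Case (I) is clear. In case (II), $\M_2(B)$ is the algebra of continuous paths in $\M_4$ from $c\oplus0$ to $c\oplus c$, where $c\in\M_2$. There is a path of $*$-homomorphisms $B\to\M_4$ from $\mathrm{ev}_s\oplus0$ to $\mathrm{ev}_s\oplus\mathrm{ev}_s$. To obtain it, first follow $\mathrm{ev}_t\oplus0$ from $t=s$ to $t=1$. Next conjugate by a path of unitaries to reach $\mathrm{ev}_0\oplus\mathrm{ev}_0$. Finally follow $\mathrm{ev}_t\oplus\mathrm{ev}_t$ from $t=0$ to $t=s$.

Each parametrization of this path by $[0,1]$ defines a $*$-homomorphism $B\to\M_2(B)$. Choose one parametrization which is constant on $[0,1/2]$ and one which is constant on $[1/2,1]$, and let $\rho_s$ be the direct sum.
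\end{proof}

With $Y_j$ and $F_j$ as in Theorem \ref{bundles}, put
\[
X_n=Y_{0,n},\qquad X=\prod_{j\geq1}Y_j,\qquad \Omega_n=[0,1]\times X_n,\qquad\Omega=[0,1]\times X.
\]
The images of $\xi\in X$ and $\omega\in\Omega$ in $X_n$ and $\Omega_n$ are denoted by $\xi_n$ and $\omega_n$. Choose a sequence $(\zeta^{(n)})_{n\geq0}$ in $\Omega$ all of whose tails are dense, and write $\zeta^{(n)}_n=(s_n,x_n)$. Define Hermitian vector bundles $E_n$ of rank $D_n$ over $X_n$ by
\[
E_0=\C,\qquad E_{n+1}=(E_n\boxtimes F_{n+1})\oplus\C^{4D_n}.
\]
Then $D_{n+1}=(k_{n+1}+4)D_n$, and
\[
\kappa_n:=D_n/K_n=\prod_{j=1}^n(1+4/k_j)
\]
increases to a finite limit $\kappa$.

Let $A_n=B\otimes\Gamma(\mathrm{End}\,E_n)$. We view its elements as endomorphisms of the bundle $\C^\ell\otimes E_n$ over $\Omega_n$. Let $\psi_n=\rho_{s_n}\otimes\mathrm{ev}_{x_n}:A_n\to\M_{4D_n}(B)$, and define injective $*$-homomorphisms
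\[
\phi_n:A_n\to A_{n+1},\qquad \phi_n(z)(t,x,y)=\big(z(t,x)\otimes1_{F_{n+1}}(y)\big)\oplus\psi_n(z)(t),
\]
where $x\in X_n$ and $y\in Y_{n+1}$. Set $A=\varinjlim(A_n,\phi_n)$ and regard each $A_n$ as a subalgebra of $A$. For $z\in\M_N(A_n)$ and $m\geq n$, we write $z(\omega_m)$ for the value of $z$ as an element of $\M_N(A_m)$. Over $\{\omega_n\}\times Y_{n,m}$ this element has the direct summand $z(\omega_n)\otimes1_{F_{n,m}}$.

The algebra $A$ is separable and ASH. In case (I) it is a unital AH algebra.

\begin{lms}\label{simple}
The algebra $A$ is simple.
\end{lms}

\begin{proof}
A nonzero closed ideal contains a nonzero $z\in A_n$ for some $n$. This element is nonzero on an open subset of $\Omega_n$, so $z(s_m,x_m)\neq0$ for infinitely many $m$. For such $m$, Lemma \ref{spread} shows that $z$ vanishes nowhere on $\Omega_{m+1}$. It is then full in $A_{m+1}$, and the ideal contains $A_{m+1}$.
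\end{proof}

For $\omega=(t,\xi)\in\Omega$ and $z\in A_n$, set
\begin{equation}\label{sigma}
\sigma_\omega(z)=\frac{\Tr z(\omega_n)}{K_n}+\sum_{m\geq n}\frac{\Tr\big(\psi_m(z)(t)\big)}{K_{m+1}}.
\end{equation}
The formula for $\phi_n$ shows that this does not depend on $n$. The $m$th term of the series is a positive trace of norm at most $4\ell D_m/K_{m+1}=\ell(\kappa_{m+1}-\kappa_m)$. So $\sigma_\omega$ extends to a nonzero trace on $A$ of norm at most $\ell\kappa$, and $\omega\mapsto\sigma_\omega$ is weak$^*$ continuous. For positive $z\in\M_N(A_n)$ we get
\begin{equation}\label{ranks}
\frac{\rank z(\omega_n)}{K_n}\leq d_{\sigma_\omega}(z)\leq\frac{\rank z(\omega_n)}{K_n}+\ell N(\kappa-\kappa_n).
\end{equation}

\begin{thms}\label{constant}
Let $a\in A\otimes\K$ be positive. If the function $f(\omega)=d_{\sigma_\omega}(a)$ is finite and continuous on $\Omega$, then it is constant.
\end{thms}

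\begin{proof}
Suppose that $f(\omega')<\alpha<f(\omega)$ for some $\omega,\omega'\in\Omega$. We shall contradict Theorem \ref{bundles}.

\emph{Choice of $n$ and $d$.} Choose $\epsilon>0$ with $d_{\sigma_\omega}((a-3\epsilon)_+)>\alpha$. Choose a positive $a_0$ in some $\M_N(A_{n_0})$ with $\|a-a_0\|<\epsilon$, and set $c=(a_0-2\epsilon)_+$. Then
\[
(a-3\epsilon)_+\precsim c\precsim(a-\epsilon)_+.
\]
Fix $n\geq n_0$ so large that
\begin{itemize}
\item $n>\max f$;
\item $\ell N(\kappa-\kappa_n)<d_{\sigma_\omega}(c)-\alpha$;
\item $f(\zeta)<\alpha$ for all $\zeta\in\Omega$ with $\zeta_n=\omega'_n$.
\end{itemize}
Put $d=\rank c(\omega_n)$. By \eqref{ranks} we have $\alpha<d/K_n\leq f(\omega)<n$. In particular, $1\leq d\leq nK_n$.

\emph{Choice of $b$.} As $\delta\searrow0$, the functions $\zeta\mapsto f(\zeta)-d_{\sigma_\zeta}((a-\delta)_+)$ decrease pointwise to zero. They are upper semicontinuous because $f$ is continuous. By Dini's theorem there is $0<\delta<\epsilon/2$ for which this function is everywhere less than $1/K_n$.

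Let $h:[0,\infty)\to[0,1]$ be continuous, zero outside $(0,\delta)$, and equal to $1$ on $[\delta/3,2\delta/3]$. The elements $h(a)$ and $(a-\delta)_+$ of $\mathrm C^*(a)$ are orthogonal, so
\begin{equation}\label{small}
d_{\sigma_\zeta}(h(a))<1/K_n,\qquad\forall\zeta\in\Omega.
\end{equation}
Choose a positive $a_1\in\M_{N'}(A_m)$, with $m\geq n$ and $N'\geq N$, such that
\[
\|a-a_1\|<\delta/3\quad\text{and}\quad\|h(a)-h(a_1)\|<1/2.
\]
Let $g$ be $0$ on $[0,\delta/3]$, $1$ on $[2\delta/3,\infty)$, and linear in between. Set $b=g(a_1)$ and $b_0=(a_1-\delta)_+$. Then $bb_0=b_0$, and
\begin{equation}\label{bprops}
b\precsim(a_1-\delta/3)_+\precsim a,\qquad b-b^2\precsim(h(a_1)-1/2)_+\precsim h(a).
\end{equation}
Since $\|a-b_0\|<4\delta/3<\epsilon$, we also have $c\precsim(a-\epsilon)_+\precsim b_0$. Let $\eta$ be the least nonzero eigenvalue of $c(\omega_n)$. After increasing $m$, we find $v\in\M_{N'}(A_m)$ with
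\begin{equation}\label{v}
\|vb_0v^*-c\|<\eta.
\end{equation}

\emph{The contradiction.} Put $r=K_m/K_n$. Embed the bundle $\C^{\ell N'}\otimes E_m$ isometrically in the trivial bundle with fibre $H$, so that $b$ becomes a continuous map $\Omega_n\times Y_{n,m}\to\K(H)$. Apply the first inequality of \eqref{ranks} at stage $m$, together with \eqref{small} and \eqref{bprops}. At every point we obtain $\rank(b-b^2)<r$ and $\rank b<nK_m$. Thus $b$ takes values in $Z_{r,nK_m}$. The same inequality gives
\begin{equation}\label{low}
\rank b(\omega_n',y)<\alpha K_m<dr,\qquad\forall y\in Y_{n,m}.
\end{equation}

Now restrict to $\{\omega_n\}\times Y_{n,m}$. Let $p$ be the support projection of the summand $c(\omega_n)\otimes1_{F_{n,m}}$ of $c$. Its range is isomorphic to $F_{n,m}^{\oplus d}$, and $pcp\geq\eta p$. By \eqref{v}, $pvb_0v^*p$ is invertible on this range. Hence $b_0^{1/2}v^*$ is fibrewise injective on it. The projection $e$ onto the image classifies $F_{n,m}^{\oplus d}$, and $b(\omega_n,y)e(y)=e(y)$ because $bb_0=b_0$.

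Join $\omega_n$ to $\omega'_n$ by a path in $\Omega_n$. Theorem \ref{bundles}, applied to $b$ along this path, contradicts \eqref{low}.
\end{proof}

\section{Operators with continuous rank function}\label{generic}

In this section $A$ is any unital simple separable infinite-dimensional C$^*$-algebra with $\T(A)\neq\emptyset$. For $h\in A_{sa}$ and $\tau\in\T(A)$, let $\nu_\tau(h)$ be the mass at zero of the spectral measure of $h$. Thus
\[
\nu_\tau(h)=\inf_j\tau(g_j(h)),\qquad g_j(t)=(1-j|t|)_+.
\]
This quantity is affine in $\tau$ and jointly upper semicontinuous in $(\tau,h)$.

\begin{lms}\label{translate}
Let $\tau\in\partial_e\T(A)$, let $C\subseteq A_{sa}$ be norm compact, and let $\epsilon,\eta>0$. There is $s\in A_{sa}$ with $\|s\|\leq\eta$ and $\nu_\tau(h+s)<\epsilon$ for all $h\in C$.
\end{lms}

\begin{proof}
The algebra $M=\pi_\tau(A)''$ is a $\mathrm{II}_1$ factor with separable predual. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. By Popa's theorem \cite{Po}, the tracial ultrapower $M^{\mathcal U}$ contains a Haar unitary which is free from $M$. It therefore contains a semicircular element $x$ of norm $\eta$ which is free from $M$. By Kaplansky's density theorem, $x$ is represented by a sequence $(s_i)$ in $A_{sa}$ with $\|s_i\|\leq\eta$.

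If no $s_i$ has the required property, choose $h_i\in C$ with $\nu_\tau(h_i+s_i)\geq\epsilon$. Let $h\in C$ be the norm limit of $(h_i)$ along $\mathcal U$. For every $j$, the trace of $g_j(h+x)$ is $\lim_{i\to\mathcal U}\tau(g_j(h_i+s_i))\geq\epsilon$. So the distribution of $h+x$ has an atom at zero. This is impossible, since the free convolution of any probability measure with a semicircle law is absolutely continuous \cite{Bi}.
\end{proof}

\begin{lms}\label{dense}
Let $L\subseteq\partial_e\T(A)$ be a compact set with property C, and let $\epsilon>0$. The set of $h\in A_{sa}$ such that $\nu_\tau(h)<\epsilon$ for all $\tau\in L$ is open and dense in $A_{sa}$.
\end{lms}

\begin{proof}
Openness follows from upper semicontinuity and the compactness of $L$. For density, let $O$ be an open ball in $A_{sa}$ with centre $h_0$. We shall find a suitable $h$ in $\overline O$.

The set $\{(\tau,h)\in L\times O\mid\nu_\tau(h)<\epsilon\}$ is open. Its fibres $O_\tau$ are nonempty by Lemma \ref{translate}. To see that they are weakly contractible, extend a given map $S^i\to O_\tau$ to a map $\varphi:D^{i+1}\to O$. Apply Lemma \ref{translate} to $C=\varphi(D^{i+1})$. If $\eta$ is small enough, then $\varphi+s$ maps $D^{i+1}$ into $O_\tau$, and $\varphi+ts$ maps $S^i$ into $O_\tau$ for $0\leq t\leq1$. So the given map is null-homotopic in $O_\tau$.

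Theorem \ref{selection} now gives a norm continuous map $\tau\mapsto h_\tau\in O_\tau$ on $L$. By compactness there is $j$ with $\max_{\tau\in L}\tau(g_j(h_\tau))<\epsilon$. Write $\|x\|_{2,\tau}^2=\tau(x^*x)$. Approximating $g_j$ by a polynomial on a bounded interval, we find $\delta>0$ such that every $h\in\overline O$ with
\begin{equation}\label{patch}
\|h-h_\tau\|_{2,\tau}^2<\delta,\qquad\forall\tau\in L,
\end{equation}
satisfies $\nu_\tau(h)\leq\tau(g_j(h))<\epsilon$ for all $\tau\in L$.

Suppose that no $h\in\overline O$ satisfies \eqref{patch}. Consider the functions in $\mathrm C(L,\mathbb R)$ which dominate $\tau\mapsto\|h-h_\tau\|^2_{2,\tau}$ for some $h\in\overline O$. They form a convex set, disjoint from the open convex set of functions with maximum less than $\delta$. The Hahn--Banach theorem gives a probability measure $\mu$ on $L$ such that
\begin{equation}\label{separate}
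\int_L\|h-h_\tau\|^2_{2,\tau}\,d\mu(\tau)\geq\delta,\qquad\forall h\in\overline O.
\end{equation}
Let $\sigma$ be the barycentre of $\mu$. The central measure of $\sigma$ is carried by $\partial_e\T(A)$, and so it equals $\mu$ because $\T(A)$ is a Choquet simplex. Hence $\pi_\sigma(A)''=\int_L^\oplus\pi_\tau(A)''\,d\mu(\tau)$. This algebra contains the self-adjoint field $(\pi_\tau(h_\tau-h_0))_\tau$, whose norm is at most the radius of $O$. Kaplansky's density theorem now contradicts \eqref{separate}.
\end{proof}

The following lemma is \cite[Theorem 2.3]{Th2}. We reproduce Thiel's short argument.

\begin{lms}[Thiel]\label{approx}
Let $f$ be a strictly positive continuous affine function on $\T(A)$, and let $\epsilon>0$. There is a positive $a$ in some $\M_N(A)$ with $|d_\tau(a)-f(\tau)|<\epsilon$ for all $\tau\in\T(A)$.
\end{lms}

\begin{proof}
There is $x\in A_+$ with $\tau(x)=f(\tau)$ for all $\tau$ \cite[Corollary 3.10]{BPT}. By Glimm's lemma there is a nonzero $e\in A_+$ with $d_\tau(e)<\epsilon$ for all $\tau$. By simplicity we can write $1=\sum_iv_i^*ev_i$ as a finite sum. Set $y=\sum_ie^{1/2}v_ixv_i^*e^{1/2}$. Then $\tau(y)=f(\tau)$ and $y\precsim e$. For an integer $N\geq\|y\|$, put $a=\bigoplus_{j=0}^{N-1}(y-j)_+$. The number $d_\tau(a)$ is the integral of $\lceil t\rceil$ against the spectral measure of $y$. It thus lies between $\tau(y)$ and $\tau(y)+d_\tau(y)$.
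\end{proof}

\begin{lms}\label{half}
Suppose that $\partial_e\T(A)$ is a countable union of compact sets with property C. For every strictly positive continuous affine function $f$ on $\T(A)$, there is a positive $b\in A\otimes\K$ such that $\iota(b)$ is continuous and $f/2<\iota(b)<f$.
\end{lms}

\begin{proof}
Lemma \ref{approx}, applied to $3f/4$, gives a positive $a\in\M_N(A)$ with $f/2<\iota(a)<f$. By lower semicontinuity and compactness, there is $\epsilon>0$ with $f/2<\iota((a-2\epsilon)_+)$.

Apply Lemma \ref{dense} to $\M_N(A)$. By Baire's theorem there is a self-adjoint $h\in\M_N(A)$ such that $\|h-(a-\epsilon)\|<\epsilon$ and $\nu_\tau(h)=0$ for every extreme $\tau$. An upper semicontinuous affine function attains its maximum at an extreme point, so $\nu_\tau(h)=0$ for every $\tau$. This means that $\iota(h_+)+\iota(h_-)=N$. Both summands are lower semicontinuous, so both are continuous. Finally, $a-2\epsilon\leq h\leq a$ gives $(a-2\epsilon)_+\precsim h_+\precsim a$. Take $b=h_+$.
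\end{proof}

\section{The proof of Theorem \ref{main}}\label{mainproof}

We treat the three parts in turn. Note that a countable sum of rank functions is a rank function, since one can rescale the operators and take their direct sum in $A\otimes\K$.

\begin{proof}[Proof of \textup{(a)}]
Let $A$ be the algebra of Section \ref{limit} in case (I). The trace $\sigma_{(t,\xi)}$ does not depend on $t$, and we denote it by $\sigma_\xi$. The series in \eqref{sigma} does not depend on $\xi$ either, and it defines a trace on $A_n$ of norm $\kappa-\kappa_n$. Thus $\tau_\xi=\sigma_\xi/\kappa$ is a tracial state. We claim that the continuous affine map
\[
\mu\longmapsto\tau_\mu=\int_X\tau_\xi\,d\mu(\xi)
\]
is a bijection from the probability measures on $X$ onto $\T(A)$.

For $g$ in the centre $\mathrm C(X_n)$ of $A_n$, the number $\tau_\mu(g)$ is $(\kappa_n/\kappa)\int g(\xi_n)\,d\mu(\xi)$ plus a term independent of $\mu$. This proves injectivity. Given $\tau\in\T(A)$ and $n$, there is a probability measure $\mu$ on $X$ such that $\tau(z)=D_n^{-1}\int\Tr z(\xi_n)\,d\mu(\xi)$ for all $z\in A_n$. The restriction of $\tau-\tau_\mu$ to $A_n$ then has norm at most $2(1-\kappa_n/\kappa)$. So the image of our map is dense. It is also compact, which proves the claim.

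It follows that $\partial_e\T(A)$ is homeomorphic to the infinite compact space $X$. By Theorem \ref{constant}, a finite continuous rank function is constant on $\partial_e\T(A)$, and hence on $\T(A)$.

Conversely, some $\M_N(A_n)$ contains a projection of rank one at each point of $X_n$. Its rank function is the constant $1/D_n$. Since $D_n\to\infty$, every positive real number is a countable sum of such constants.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Let $A$ be the algebra of Section \ref{limit} in case (II). Every $z\in A_n$ satisfies $\Tr z(1,x)=2\Tr z(0,x)$. Letting $n\to\infty$ in \eqref{sigma}, we obtain
\[
\sigma_{(1,\xi)}=2\sigma_{(0,\xi)},\qquad\forall\xi\in X.
\]
If $a$ has a finite continuous rank function, then $\omega\mapsto d_{\sigma_\omega}(a)$ is finite and continuous. It is constant by Theorem \ref{constant}, and the displayed identity forces the constant to be zero. Nonzero traces on a simple C$^*$-algebra are faithful, so $a=0$.
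\end{proof}

\begin{proof}[Proof of \textup{(c)}]
First let $f$ be strictly positive, continuous and affine. Apply Lemma \ref{half} to $f$ to obtain $b_1$. The function $f-\iota(b_1)$ is again strictly positive, continuous and affine, so the lemma applies to it and gives $b_2$. Continuing in this way, we obtain $b_1,b_2,\ldots$ with
\[
0<f-\sum_{j=1}^n\iota(b_j)<2^{-n}f.
\]
Hence $f=\sum_j\iota(b_j)$ is a rank function.

Since $\T(A)$ is metrizable, any $f\in\SAff(\T(A))$ is the supremum of a sequence of continuous affine functions $0<f_1<f_2<\cdots$. Then $f=f_1+\sum_j(f_{j+1}-f_j)$ is a countable sum of rank functions.
\end{proof}

\section{Applications}\label{apps}

\subsection{The hypotheses of Dadarlat and Toms}
Theorem \ref{main}(c) shows that condition (i) of Section \ref{intro} by itself implies that all ranks occur. The other two conditions do not, even when taken together.

\begin{cors}
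There is a unital simple separable AH algebra which satisfies conditions \textup{(ii)} and \textup{(iii)} of Section \ref{intro}, and in which not all ranks occur.
\end{cors}

\begin{proof}
Let $A$ be the algebra constructed for Theorem \ref{main}(a). Only (iii) needs proof. A finite-valued nonnegative affine function $f$ on $\T(A)$ is bounded: if $f(\tau_j)\geq4^j$ for all $j\geq1$, then $f(\sum_j2^{-j}\tau_j)=\infty$. It therefore suffices to approximate each bounded $f\in\SAff(\T(A))$ uniformly by rank functions.

Fix $n$ and a rank one projection $p\in\M_N(A_n)$, so that $K_n\sigma_\xi(p)=\kappa/\kappa_n$. Given an open set $U\subseteq X$, choose positive contractions $g_m\in\mathrm C(X_m)$, $m\geq n$, such that $U=\bigcup_m\{\xi\mid g_m(\xi_m)>0\}$. Regard $g_m$ as a central element of $\M_N(A_m)$, and set $b_U=\sum_{m\geq n}2^{-m}g_mp$.

At the point $\xi_m$, the range of $p$ contains the range of $p(\xi_n)\otimes1_{F_{n,m}}$. This subspace contributes $1/K_n$ to $\sigma_\xi(p)$. The partial sum $\sum_{j=n}^m2^{-j}g_jp$ acts on it as the scalar $\sum_{j=n}^m2^{-j}g_j(\xi_j)$. Letting $m\to\infty$, we find that
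\[
\chi_U(\xi)\leq K_n\,d_{\sigma_\xi}(b_U)\leq\chi_U(\xi)+\kappa/\kappa_n-1.
\]
Let $b$ be the direct sum of the elements $b_U$ for the sets $U=\{\xi\mid\kappa K_nf(\tau_\xi)>i\}$, where $i$ is an integer with $1\leq i\leq\kappa K_n\|f\|$. Then
\[
-\frac1{\kappa K_n}\leq d_{\tau_\xi}(b)-f(\tau_\xi)\leq\|f\|\,(\kappa/\kappa_n-1),\qquad\forall\xi\in X.
\]
Lower semicontinuous affine functions satisfy the barycentric formula, so these bounds hold on all of $\T(A)$. They tend to zero as $n\to\infty$.
\end{proof}

\subsection{Trace spaces of stably projectionless algebras}
A simple nonunital C$^*$-algebra is often studied by passing to a stably isomorphic algebra whose traces are bounded and whose tracial state space is compact. Without a regularity hypothesis, this reduction can fail.

\begin{cors}
Let $A$ be the algebra constructed for Theorem \ref{main}\textup{(b)}, and let $D$ be a nonzero hereditary subalgebra of $A\otimes\K$. Then $D$ has an unbounded densely defined lower semicontinuous trace, or $\T(D)$ is not weak$^*$ compact.
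\end{cors}

\begin{proof}
Suppose that neither holds, and let $a\in D$ be strictly positive. Then $f(\omega)=d_{\sigma_\omega}(a)$ is the norm of $\sigma_\omega|_D$, and it is finite and nonzero. Let $\omega^{(i)}\to\omega$ in $\Omega$, and suppose that $f(\omega^{(i)})\to c\in[0,\infty]$. After passing to a subsequence, the tracial states $f(\omega^{(i)})^{-1}\sigma_{\omega^{(i)}}|_D$ converge to some $\tau\in\T(D)$.

Let $g\geq0$ be a continuous function which vanishes near zero and has $g(a)\neq0$. Then $g(a)=y^*y$ for some $y$ with $yy^*$ in a matrix algebra over $A$, so $\sigma_{\omega^{(i)}}(g(a))\to\sigma_\omega(g(a))$. Since $\tau(g(a))>0$, it follows that $\sigma_\omega(g(a))=c\,\tau(g(a))$. Letting $g$ increase to $\chi_{(0,\infty)}$ gives $f(\omega)=c$. Thus $f$ is continuous. The proof of Theorem \ref{main}(b) now gives $a=0$, a contradiction.
\end{proof}

\end{document}
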